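\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Strong uniqueness and special holonomy]
{Strong Uniqueness for Ricci Flow from Metrics with Special Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 53C27, 53C29}
\keywords{Ricci flow, strong uniqueness, parallel spinor, Calabi-Yau metric, instantaneous completeness}

\begin{abstract}
We prove that a complete metric whose universal cover carries a parallel spinor is stationary along every smooth instantaneously complete Ricci flow. This applies to all complete Ricci-flat K\"ahler metrics and to all complete metrics with holonomy $G_2$ or $\mathrm{Spin}(7)$. The initial metric may be collapsed and may have unbounded curvature. The flow is not assumed to be K\"ahler or Hermitian, or to satisfy any bound. The proof is based on a pointwise inequality between the Dirac operator and the scalar curvature which is preserved by the flow. We also obtain a local estimate for the loss of volume, with constants independent of the curvature and of the degree of collapse.
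\end{abstract}

\maketitle

\section{Introduction}

Hamilton \cite{Ham} proved that Ricci flow on a closed manifold is determined by its initial metric. On noncompact manifolds, Chen and Zhu \cite{CZ} proved the same for complete flows of bounded curvature. Kotschwar \cite{Kot} and Lee \cite{Lee} later weakened the curvature bound. The problem of \emph{strong uniqueness} is to remove every assumption on the flow other than completeness. Chen \cite{Chen} obtained the first such results, in dimensions two and three, and asked whether Euclidean space is stationary along all complete Ricci flows in higher dimensions. Topping \cite{Top} settled the problem for all surfaces.

Two recent papers of Huang and Peng treat higher dimensions. In \cite{HP1} they prove strong uniqueness for Chern-Ricci flow under hypotheses on a reference metric. Their motivating case \cite[Theorem~A.1]{HP1} is that a complete Ricci-flat K\"ahler metric is stationary among complete \emph{K\"ahler}-Ricci flows. For Riemannian Ricci flows they reach this conclusion in complex dimension two, provided that the flow stays Hermitian for the given complex structure \cite[Section~5]{HP1}. In \cite{HP2} they prove a pseudolocality theorem for complete flows. Together with Lee's theorem, it gives strong uniqueness when the initial Ricci curvature is bounded below and the injectivity radius has a positive lower bound. In particular, this answers Chen's question.

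For a Ricci-flat metric, a lower bound on the injectivity radius forces bounded curvature \cite{And}. Many complete Calabi-Yau manifolds have no such lower bound, and some have unbounded curvature; see Section~\ref{sec:examples}. Pseudolocality then controls the flow only for a time which tends to zero at infinity. In this paper we prove strong uniqueness for all of these metrics, in the class of all Riemannian Ricci flows.

We first fix notation. Manifolds are connected, without boundary, and of real dimension $n\ge2$. A Ricci flow is a solution of
\[
 \partial_tg=-2\Ric
\]
which is smooth on $M\times[0,S]$. It is \emph{instantaneously complete} if $g(t)$ is complete for $t>0$. We write $R$ for the scalar curvature, $dV_t$ for the volume measure, $B_t(p,r)$ for metric balls, and $\Box=\partial_t-\Delta$. On a spin manifold we follow the conventions of \cite{LM}. Thus $v\cdot v=-|v|^2$, the Dirac operator is $D=\sum_ie_i\cdot\nabla_i$, and the Lichnerowicz formula is
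\begin{equation}\label{eq:lich}
 D^2=-\Delta+\frac R4,\qquad \Delta=-\nabla^*\nabla .
\end{equation}
A metric with a nonzero parallel spinor is Ricci-flat \cite{Hit}, so it is a stationary solution. Our main theorem says that there is no other solution.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a complete Riemannian manifold whose universal cover is spin and carries a nonzero parallel spinor. Let $g(t)$, $t\in[0,S]$, be an instantaneously complete Ricci flow with $g(0)=g_0$. Then
\[
 g(t)\equiv g_0\quad\text{for all}\quad 0\le t\le S.
\]
\end{theorem}

There is no assumption on the curvature, injectivity radius or topology of $(M,g_0)$ beyond the existence of the spinor. The hypothesis can be checked on the holonomy group.

\begin{corollary}\label{cor:holonomy}
Let $g_0$ be a complete metric which is either Ricci-flat and K\"ahler, or has restricted holonomy contained in a product of groups $SU(m)$, $Sp(m)$, $G_2$ and $\mathrm{Spin}(7)$ acting in the standard way. Then every instantaneously complete Ricci flow starting from $g_0$ is stationary.
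\end{corollary}

This removes the K\"ahler assumption on the flow from \cite[Theorem~A.1]{HP1}. It also removes the Hermitian assumption and the restriction to surfaces from the Ricci-flat case of \cite[Section~5]{HP1}. For $M=\mathbb R^n$ we obtain a new and short answer to Chen's question, which uses neither pseudolocality nor a uniqueness theorem for flows with curvature bounds.

The second result is a local and quantitative form of Theorem~\ref{thm:main}. Here the initial metric may be incomplete.

\begin{theorem}\label{thm:local}
For every integer $m\ge1$ there is $C=C(n,m)$ with the following property. Let $g(t)$, $t\in[0,S]$, be an instantaneously complete Ricci flow on a spin manifold $M^n$, and let $B=B_0(p,r)$ be relatively compact in $M$. Suppose that for some $\kappa\ge0$ there is a smooth section $\psi_0$ over $B$ of the spinor bundle of $(M,g(0))$ such that
\[
 |\psi_0|=1,\qquad |D\psi_0|^2\le\kappa,\qquad R(\cdot,0)\ge-\kappa\qquad\text{on } B .
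\]
Then for all $t\in(0,S]$ and all measurable $\Omega\subset B_0(p,r/2)$,
\begin{equation}\label{eq:local}
 \Vol_t(\Omega)\ge\Vol_0(\Omega)
 -C\Big(\sqrt{\kappa t}+\Big(\frac t{r^2}\Big)^{m}\Big)\Vol_0(B).
\end{equation}
\end{theorem}

Like Perelman's pseudolocality theorem \cite{Per}, this says that a region cannot be destroyed quickly by what happens outside it. The conclusion concerns volume rather than curvature, but the region may be arbitrarily collapsed and arbitrarily close to singular. The spin structure has to be defined on all of $M$; see Example~\ref{ex:cigar}.

The idea of the proofs is as follows. We evolve the parallel unit spinor by the heat equation along the unknown flow, and put $\sigma=1-|\psi|^2$. The source terms in the heat equations for $R$ and $\sigma$ are $2|\Ric|^2$ and $2|\nabla\psi|^2$. The source term for $D\psi$ is bounded by $|\Ric|\,|\nabla\psi|$, and the full curvature tensor does not appear. The maximum principle therefore gives
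\begin{equation}\label{eq:key}
 |D\psi|^2\le\frac14R\,\sigma .
\end{equation}
If $M$ were closed, \eqref{eq:lich} and \eqref{eq:key} would give
\[
 \frac d{dt}\int\sigma\,dV_t=\int\Big(2|D\psi|^2-\frac R2(1+\sigma)\Big)dV_t\le-\frac12\int R\,dV_t .
\]
Since $\sigma$ starts at zero and both $\sigma$ and $R$ are nonnegative, this forces $R\equiv0$. On a noncompact manifold we localize this computation. The error terms carry a power of $\sigma$ close to one, which is enough to overcome the polynomial volume growth of $g_0$.

The use of spinors to prove rigidity goes back to Lichnerowicz and to Witten \cite{Wit}. Dai, Wang and Wei \cite{DWW} used parallel spinors to prove linear stability of closed Ricci-flat manifolds, and Deruelle and Kr\"oncke \cite{DK} proved dynamical stability in the ALE case. These results concern small perturbations of a metric of bounded geometry. Baldauf and Ozuch \cite{BO} related Perelman's functional to the energy of weighted harmonic spinors. Absorbing a Ricci term into the evolution of $R$ is a device that Bamler and Zhang \cite{BZ} used for the scalar heat equation. We have not found \eqref{eq:key} in the literature. Our method does not treat Ricci-flat metrics of generic holonomy, or K\"ahler metrics which are not Ricci-flat.

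Section~\ref{sec:mp} collects maximum principles and cutoff functions. Section~\ref{sec:spinor} contains the spinor estimates and the proof of Theorem~\ref{thm:main}; this proof does not use Lemma~\ref{lem:u} or Proposition~\ref{prop:localmp}. Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}. Section~\ref{sec:examples} contains the proof of Corollary~\ref{cor:holonomy} and some examples.

\section{Some maximum principles}\label{sec:mp}

In this section and the next, $g(t)$ is a Ricci flow which is complete for every $t\in[0,S]$. We begin with Chen's maximum principle \cite[Proposition~2.1]{Chen}, in the form given in \cite[Proposition~2.1]{HP1} with the sign reversed. It requires no growth condition.

\begin{proposition}\label{prop:mp}
Let $\delta>0$ and $f\in C(M\times[0,S])$. Suppose that $f$ is smooth and $\Box f\le-\delta f^2$ wherever $f>0$ and $t>0$. If $f(\cdot,0)\le K$ for some $K\in[0,\infty]$, then
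\[
 f\le\frac K{1+\delta Kt}\qquad\text{on } M\times(0,S].
\]
For $K=\infty$ the right-hand side means $1/(\delta t)$.
\end{proposition}

Since $\Box R=2|\Ric|^2\ge\frac2nR^2$, it follows that $R\ge-n/(2t)$ and that the condition $R\ge0$ is preserved.

By a \emph{subsolution} we mean a locally Lipschitz function $\phi$ on $M\times[0,S]$ with $\Box\phi\le0$ in the sense of distributions. Positive parts of subsolutions are subsolutions, and so are powers $\phi^k$, $k\ge1$, of nonnegative subsolutions. Let $\phi\ge0$ be a compactly supported subsolution and let $v\ge0$ be smooth. Since $\partial_tdV_t=-R\,dV_t$, we have for almost every $t$
\begin{equation}\label{eq:weight}
 \frac d{dt}\int v\phi\,dV_t\le\int\Big((\partial_tv-Rv)\phi-\langle\nabla v,\nabla\phi\rangle\Big)dV_t .
\end{equation}
In particular, if $R\ge-K$ on $\{\phi>0\}$, then
\begin{equation}\label{eq:volume}
 \int\phi\,dV_t\le e^{Kt}\int\phi\,dV_0 .
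\end{equation}

\begin{lemma}\label{lem:rho}
Let $p\in M$. There is a proper locally Lipschitz function $\rho$ on $M\times[0,S]$ such that $\rho\ge d_t(p,\cdot)$, $|\nabla\rho|\le1$, and $-\rho$ is a subsolution.
\end{lemma}

\begin{proof}
Let $d=d_t(p,\cdot)$. By completeness and smoothness, every time $t$ has a neighborhood on which $B_s(p,r)\subset B_t(p,r+1)$. Hence $d$ is proper on $M\times[0,S]$, and $\Ric$ is bounded on $\{d\le1\}$. Perelman's estimate \cite[Lemma~8.3(a)]{Per} gives $c>0$ with $\Box d\ge-c$ on $\{d>1\}$ in the barrier sense. Since $d$ is locally Lipschitz, and locally semiconcave in space on this set, the inequality also holds in the sense of distributions.

Choose a smooth convex function $\varphi$ with $\varphi=3$ on $[0,2]$ and $\varphi(s)=s$ for $s\ge4$. Then $0\le\varphi'\le1$, $\varphi(s)\ge s$, and $\Box\varphi(d)\ge-c-\sup\varphi''$. Take $\rho=\varphi(d)+(c+\sup\varphi'')t$.
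\end{proof}

We will use bounded solutions of heat equations. Consider a Hermitian vector bundle over $M\times[0,S]$ with a metric connection, and a smooth section $\psi_0$ at time zero with $|\psi_0|\le1$. Then there is a smooth solution of
\begin{equation}\label{eq:heat}
 \nabla_t\psi=\Delta\psi,\qquad\psi(\cdot,0)=\psi_0,\qquad|\psi|\le1 .
\end{equation}
To see this, exhaust $M$ by smooth compact domains, cut off $\psi_0$ near their boundaries, and solve the Dirichlet problems. The solutions have norm at most one, because $\Box|\psi|^2=-2|\nabla\psi|^2$. By interior estimates, a subsequence converges smoothly on compact subsets of $M\times[0,S]$.

The rest of this section is needed only for Theorem~\ref{thm:local}. Let $\chi\in C_c^\infty(M)$ satisfy $0\le\chi\le1$ and $|\nabla\chi|_{g(0)}\le4/r$. Let $u$ be a solution of $\Box u=0$ with $u(\cdot,0)=\chi$ and $0\le u\le1$, constructed as above. The second estimate below is a variant of the one in \cite{BZ}.

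\begin{lemma}\label{lem:u}
For $t>0$ we have
\[
 |\nabla u|\le\frac5r,\qquad|\partial_tu|\le\frac{10}r\Big(R+\frac{2n}t\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Along Ricci flow, $\Box|\nabla u|^2=-2|\nabla^2u|^2$ and $\Box\Delta u=2\langle\Ric,\nabla^2u\rangle$. The function $f=(8+u^2)|\nabla u|^2$ satisfies
\[
 \Box f\le-16|\nabla^2u|^2-2|\nabla u|^4+8|\nabla u|^2|\nabla^2u|\le-|\nabla u|^4\le-\frac{f^2}{81}.
\]
Proposition~\ref{prop:mp} gives $f\le144/r^2$. Hence $|\nabla u|\le L:=5/r$.

For $a>0$ let $f=\pm\Delta u+a(|\nabla u|^2-L^2)-R/a$. Then $f\le|\Delta u|+|R|/a$, and so, wherever $f>0$,
\[
 \Box f\le-a|\nabla^2u|^2-\frac1a|\Ric|^2\le-\frac a{2n}\Big(|\Delta u|+\frac{|R|}a\Big)^2\le-\frac a{2n}f^2 .
\]
Proposition~\ref{prop:mp} with $K=\infty$ gives $|\Delta u|\le aL^2+a^{-1}(R+2n/t)$. Now minimize over $a$.
\end{proof}

The next statement is in the spirit of the local maximum principles of Lee and Tam \cite{LT}. Using $u$ in place of the distance function avoids any curvature assumption.

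\begin{proposition}\label{prop:localmp}
Let $m\ge1$, $c\in[0,1)$, $\delta>0$ and $f\in C(M\times[0,S])$. Suppose that $f$ is smooth and $\Box f\le-\delta f^2$ wherever $f>0$, $u>c$ and $t>0$. If $f(\cdot,0)\le0$ on $\{\chi>c\}$, then
\[
 f\le\frac{C_m}\delta\,\frac{t^m}{\big(r(u-c)\big)^{2m+2}}\qquad\text{on }\{u>c\}.
\]
\end{proposition}

\begin{proof}
Let $s=r(u-c)/5$, so that $\Box s=0$ and $|\nabla s|\le1$. Put $N=(2m+2)(2m+3)$ and $A=N(N/m)^m$. For $\varepsilon>0$ define
\[
 \beta=\frac A\delta\,\frac{(t+\varepsilon)^m}{s^{2m+2}}\qquad\text{on }\{s>0\}.
\]
Then
\[
 \Box\beta\ge\Big(\frac m{t+\varepsilon}-\frac N{s^2}\Big)\beta .
\]
If $(t+\varepsilon)/s^2\le m/N$, the right-hand side is nonnegative. Otherwise $\delta\beta\ge N/s^2$. In both cases $\Box\beta\ge-\delta\beta^2$.

Extend $h=(f-\beta)_+$ by zero to $\{s\le0\}$. Since $\beta\to\infty$ as $s\to0$, the function $h$ is continuous. It vanishes at $t=0$, and $\Box h\le-\delta(f^2-\beta^2)\le-\delta h^2$ wherever $h>0$. Proposition~\ref{prop:mp} gives $h=0$, and we let $\varepsilon\to0$.
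\end{proof}

\section{Spinor estimates and strong uniqueness}\label{sec:spinor}

Assume now that $M$ is spin. Pull back $TM$ to $M\times[0,S]$, give it the metric $g(t)$, and extend the Levi-Civita connections by $\nabla_tV=\partial_tV-\Ric(V)$. This is a metric connection. The spin structure of $M$ extends to this bundle. We obtain a spinor bundle over $M\times[0,S]$ with a metric connection compatible with Clifford multiplication, whose restriction to each time slice is the usual one.

Let $\psi$ be a spinor solving \eqref{eq:heat}, and put
\[
 \sigma=1-|\psi|^2\in[0,1].
\]

\begin{lemma}\label{lem:evolution}
We have
\begin{align}
 \Box\sigma&=2|\nabla\psi|^2,\label{eq:boxsigma}\\
 \partial_t\sigma&=2\re\langle D^2\psi,\psi\rangle-\frac R2(1-\sigma),\label{eq:dtsigma}\\
 (\nabla_t-\Delta)D\psi&=\sum_j\Ric(e_j)\cdot\nabla_j\psi .\label{eq:boxD}
\end{align}
\end{lemma}

\begin{proof}
The first two identities follow from \eqref{eq:heat} and \eqref{eq:lich}. For the third we recall the variation of the Dirac operator \cite{BG} in the case of Ricci flow.

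Take a local orthonormal frame with $\nabla_te_i=0$. Then $[\partial_t,e_i]=\Ric(e_i)$. By the variation formula for the Levi-Civita connection, the curvature in the directions $(\partial_t,e_i)$ maps $e_k$ to $\sum_lT_{ikl}e_l$, where
\[
 T_{ikl}=\nabla_lR_{ik}-\nabla_kR_{il}.
\]
It therefore acts on spinors by $\frac14\sum_{k,l}T_{ikl}\,e_k\cdot e_l$. The totally antisymmetric part of $T$ vanishes, and $\sum_iT_{iil}=\frac12\nabla_lR$ by the contracted Bianchi identity. Hence
\[
 \frac14\sum_{i,k,l}T_{ikl}\,e_i\cdot e_k\cdot e_l=-\frac12\sum_{i,l}T_{iil}\,e_l=-\frac14\nabla R ,
\]
and so
\[
 \nabla_tD\psi=D\nabla_t\psi+\sum_j\Ric(e_j)\cdot\nabla_j\psi-\frac14\nabla R\cdot\psi .
\]
On the other hand, \eqref{eq:lich} gives $D\Delta\psi=\Delta D\psi+\frac14\nabla R\cdot\psi$. The terms containing $\nabla R$ cancel, which proves \eqref{eq:boxD}.
\end{proof}

For constants $a>0$, $b>1$ and $K\ge0$, consider
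\begin{equation}\label{eq:Q}
 Q=|D\psi|-\frac b4\Big(a(R+K)+\frac\sigma a\Big).
\end{equation}

\begin{lemma}\label{lem:Q}
Wherever $Q>0$ and $R+K\ge0$, the function $Q$ is smooth and
\[
 \Box Q\le-\frac{b-1}{2an}\,Q^2 .
\]
\end{lemma}

\begin{proof}
At such a point $0<Q\le|D\psi|$, so $Q$ is smooth nearby. The right-hand side of \eqref{eq:boxD} has norm at most $\sum_j|\Ric(e_j)||\nabla_j\psi|\le|\Ric||\nabla\psi|$. By Kato's inequality, \eqref{eq:boxsigma} and $\Box R=2|\Ric|^2$,
\[
 \Box Q\le|\Ric||\nabla\psi|-\frac b2\Big(a|\Ric|^2+\frac{|\nabla\psi|^2}a\Big)\le-\frac{b-1}{2a}|\nabla\psi|^2 .
\]
Finally, $n|\nabla\psi|^2\ge|D\psi|^2\ge Q^2$.
\end{proof}

\begin{proposition}\label{prop:key}
If $R\ge0$ and $|D\psi|^2\le\frac14R\sigma$ at $t=0$, then both inequalities hold on $M\times[0,S]$.
\end{proposition}

\begin{proof}
We already know that $R\ge0$ is preserved. Take $K=0$ in \eqref{eq:Q}. Then $Q\le0$ at $t=0$, so $Q\le0$ everywhere by Lemma~\ref{lem:Q} and Proposition~\ref{prop:mp}. Let $b\to1$ and take the infimum of $aR+\sigma/a$ over $a>0$.
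\end{proof}

We next localize the computation from the introduction. For later use we allow a larger constant than $\frac14$ and some error terms. The exponent $1+\varepsilon$ in the proof plays the same role as the large exponent in Yudovich's uniqueness argument for the Euler equations \cite{Yud}.

\begin{proposition}\label{prop:integral}
Let $\eta$ be a compactly supported subsolution with $0\le\eta\le1$ and $|\nabla\eta|\le L$, and let $V=\sup_t\Vol_t\{\eta(\cdot,t)>0\}$. Let $K,\theta\ge0$. Suppose that on $\{\eta>0\}$ we have
\[
 R+K\ge0,\qquad|D\psi|^2\le\frac25(R+K)\sigma,
\]
and that $\sigma\le\theta$ on this set at $t=0$. Then for every integer $k\ge3$,
\[
 \int_0^S\!\!\int(R+K)\eta^k\,dV_t\,dt\le C_k\big(\theta+KS+(L^2S)^{k/2}\big)V,
\]
where $C_k$ depends only on $k$.
\end{proposition}

\begin{proof}
Multiplying $\psi$ by a constant slightly less than one preserves the hypotheses, with a slightly larger $\theta$. So we may assume that $\sigma>0$. Put
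\[
 \bar R=R+K,\qquad\phi=\eta^k,\qquad w=k^2\eta^{k-2}|\nabla\eta|^2,\qquad\varepsilon=\frac2k,
\]
so that $|\nabla\phi|^2=\phi w$. Write $\iint$ for the integral over $M\times[0,S]$, and define the finite quantities
\begin{gather*}
 Y=\sup_t\int\sigma\phi\,dV_t,\qquad Z=\iint\bar R\phi,\qquad E=(\theta+KS)V,\\
 G=\iint|\nabla\sigma||\nabla\phi|,\qquad H=\iint\sigma^{1-\varepsilon}w .
\end{gather*}
Note that $\iint\sigma w\le H$ and $K\iint\phi\le E$.

Integrating by parts and using the bound for $D\psi$, we get
\begin{equation}\label{eq:D2}
 \begin{aligned}
 \int\re\langle D^2\psi,\psi\rangle\phi
 &\le\int\big(|D\psi|^2\phi+|D\psi||\nabla\phi|\big)\\
 &\le\int\Big(\frac25\bar R\sigma\phi+\frac1{20}\bar R\phi+2\sigma w\Big).
 \end{aligned}
\end{equation}
Apply \eqref{eq:weight} with $v=\sigma$, and use \eqref{eq:dtsigma} and \eqref{eq:D2}. This gives
\[
 \frac d{dt}\int\sigma\phi\le\int\Big(\frac45\bar R\sigma+\frac1{10}\bar R-\frac R2(1+\sigma)\Big)\phi
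 +\int\big(4\sigma w+|\nabla\sigma||\nabla\phi|\big).
\]
Since $0\le\sigma\le1$, the expression in the first bracket is at most
\[
 \frac3{10}\bar R\sigma-\frac25\bar R+K\le-\frac1{10}\bar R+K .
\]
Integrating in time, we obtain
\begin{equation}\label{eq:YZ}
 Y+Z\le C(G+H+E).
\end{equation}

We now estimate $G$. By \eqref{eq:boxsigma} and \eqref{eq:dtsigma},
\[
 |\nabla\psi|^2=\re\langle D^2\psi,\psi\rangle-\frac R4(1-\sigma)-\frac12\Delta\sigma .
\]
Multiply by $\phi$ and integrate. By \eqref{eq:D2}, \eqref{eq:YZ} and $R\ge-K$,
\begin{equation}\label{eq:gradpsi}
 \iint|\nabla\psi|^2\phi\le C(Z+G+H+E)\le C(G+H+E).
\end{equation}
The function $v=\sigma^{1+\varepsilon}$ satisfies $0\le v\le\sigma$, $|\nabla v|\le2|\nabla\sigma|$ and
\[
 \partial_tv\le\Delta v+4|\nabla\psi|^2-\varepsilon\sigma^{\varepsilon-1}|\nabla\sigma|^2 .
\]
We insert this into \eqref{eq:weight}, integrate the term $\phi\Delta v$ by parts, and use \eqref{eq:gradpsi}. The result is
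\[
 I:=\iint\sigma^{\varepsilon-1}|\nabla\sigma|^2\phi\le\frac C\varepsilon(G+H+E).
\]
By the Cauchy-Schwarz inequality, $G^2\le IH\le C_k(G+H+E)H$. Hence $G\le C_k(H+E)$, and \eqref{eq:YZ} becomes
\[
 Y+Z\le C_k(H+E).
\]

Finally, $\eta^{k-2}=\phi^{1-\varepsilon}$, so $\sigma^{1-\varepsilon}w\le k^2L^2(\sigma\phi)^{1-\varepsilon}$. H\"older's inequality gives
\[
 H\le k^2L^2S\,Y^{1-\varepsilon}V^\varepsilon .
\]
By Young's inequality, $C_kH\le\frac12Y+C_k'(L^2S)^{k/2}V$. Absorbing $\frac12Y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The flow lifts to a complete flow on the universal cover. So we may assume that $M$ is spin and that $g_0$ has a parallel spinor $\psi_0$ of unit length. Let $\psi$ solve \eqref{eq:heat}. At $t=0$ we have $R=0$, $D\psi=0$ and $\sigma=0$. By Proposition~\ref{prop:key},
\[
 R\ge0\quad\text{and}\quad|D\psi|^2\le\frac14R\sigma\qquad\text{on }M\times[0,S].
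\]

Let $\rho$ be as in Lemma~\ref{lem:rho}. For $r>0$, the function $\eta_r=(1-\rho/r)_+$ is a compactly supported subsolution with $|\nabla\eta_r|\le1/r$. We have $\eta_{2r}\ge\frac12$ on $\{\eta_r>0\}$. Thus \eqref{eq:volume} and Bishop's inequality for the Ricci-flat metric $g_0$ give
\[
 \Vol_t\{\eta_r>0\}\le2\int\eta_{2r}\,dV_0\le2\Vol_0B_0(p,2r)\le C_nr^n .
\]
Apply Proposition~\ref{prop:integral} with $K=\theta=0$ and $k=n+1$. We obtain
\[
 \int_0^S\!\!\int R\,\eta_r^{n+1}\,dV_t\,dt\le\frac{C_nS^{(n+1)/2}}r .
\]
As $r\to\infty$, the functions $\eta_r$ increase to $1$. Hence $R\equiv0$. Then $2|\Ric|^2=\Box R=0$, so $g(t)\equiv g_0$.
\end{proof}

\section{A local estimate}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. We repeat the argument above on a superlevel set of the function $u$ from Section~\ref{sec:mp}. We then show that most points of the initial ball stay in that set.

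\begin{proof}[Proof of Theorem~\ref{thm:local}]
Constants denoted by $C$ depend only on $n$ and $m$. By scaling and restricting the time interval, we may take $t=S=1$. Put
\[
 \theta=\sqrt\kappa+r^{-2m},\qquad B'=B_0(p,r/2),\qquad J_t=\frac{dV_t}{dV_0}.
\]
It suffices to prove
\begin{equation}\label{eq:goal}
 \int_{B'}(1-J_S)_+\,dV_0\le C\theta\Vol_0(B).
\end{equation}
The left-hand side is at most $\Vol_0(B)$, so we may assume that $\theta$ is small in terms of $n$ and $m$. In particular, $r$ is large and $\kappa<\theta$.

Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, $\chi=1$ on $B'$ and $|\nabla\chi|<4/r$. On $\supp\chi$ we have $|D\psi_0|<\theta$ and $R>-\theta$. Extend $\psi_0$ by $\nabla_t\psi_0=0$. These three strict inequalities persist for a short time, and apart from $|\psi_0|=1$ they are all that we use about the initial data. We can therefore run the argument on $[s,1]$, with the same sets $B$ and $B'$, and let $s\to0$. So we assume that $g(0)$ is complete and $S\le1$. Let $u$ be the solution of the heat equation with initial value $\chi$.

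We first prove the pointwise estimates. Apply Proposition~\ref{prop:localmp} to $f=-R-\theta$, with $c=0$ and $\delta=2/n$. Since $r^{-2m-2}\le\theta$, we find $K_1=C\theta$ such that
\begin{equation}\label{eq:Rlocal}
 R+K_1\ge4\theta\qquad\text{on }\{u\ge1/8\}.
\end{equation}
Choose $\chi'\in C_c^\infty(B)$ with $0\le\chi'\le1$ and $\chi'=1$ near $\supp\chi$. Let $\psi$ solve \eqref{eq:heat} with initial value $\sqrt{1-\theta}\,\chi'\psi_0$. On $\supp\chi$ at $t=0$, we have $\sigma=\theta$ and $|D\psi|\le\theta$.

Consider the function $Q$ in \eqref{eq:Q}, with $b=5/4$ and $K=K_1$. By \eqref{eq:Rlocal}, on $\{\chi>1/8\}$ at $t=0$ we have $Q\le\theta-\frac12\sqrt{4\theta\cdot\theta}=0$. By Lemma~\ref{lem:Q}, Proposition~\ref{prop:localmp} applies with $c=1/8$ and $\delta=1/(8an)$. It gives $Q\le Ca\theta$ on $\{u\ge1/4\}$. So there is $K=C\theta\ge K_1$, independent of $a$, such that
\[
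 |D\psi|\le\frac5{16}\Big(a(R+K)+\frac\sigma a\Big)\qquad\text{on }\{u\ge1/4\}
\]
for all $a>0$. We may assume that $K\le1$. Minimizing over $a$ gives
\[
 |D\psi|^2\le\frac{25}{64}(R+K)\sigma\le\frac25(R+K)\sigma\qquad\text{on }\{u\ge1/4\}.
\]

We next apply the integral estimate. Let $\rho$ be as in Lemma~\ref{lem:rho}. For $0<\varepsilon\le1/r$ put
\[
 \eta=\Big(u-\frac14-\varepsilon\rho\Big)_+,\qquad\eta'=\Big(u-\frac18-\varepsilon\rho\Big)_+ .
\]
Both are compactly supported subsolutions, and $|\nabla\eta|\le6/r$ by Lemma~\ref{lem:u}. Since $\eta'\ge1/8$ on $\{\eta>0\}$, inequalities \eqref{eq:volume} and \eqref{eq:Rlocal} give $\Vol_t\{\eta>0\}\le8e\Vol_0(B)$. Apply Proposition~\ref{prop:integral} with $k=2m+2$ and let $\varepsilon\to0$. We obtain
\begin{equation}\label{eq:Rintegral}
 \iint_{\{u\ge1/2\}}(R+K)\,dV_t\,dt\le C\theta\Vol_0(B).
\end{equation}

It remains to pass from the set $\{u\ge1/2\}$ to $B'$. For $x\in B'$, let $\tau=\tau(x)\in(0,S]$ be the largest time such that $u(x,\cdot)\ge1/2$ on $[0,\tau]$. Since $\partial_tJ_t=-RJ_t$,
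\[
 1-J_\tau(x)=\int_0^\tau RJ_t\,dt\le\int_0^\tau(R+K)J_t\,dt .
\]
Hence \eqref{eq:Rintegral} implies
\begin{equation}\label{eq:stopped}
 \int_{B'}(1-J_\tau)_+\,dV_0\le C\theta\Vol_0(B).
\end{equation}
Suppose that $\tau(x)<S$. Then $u(x,\cdot)$ drops from $1$ to $1/2$ on $[0,\tau]$. By Lemma~\ref{lem:u} and the Cauchy-Schwarz inequality,
\[
 \frac12\le\frac{10}r\bigg[\Big(\int_0^\tau(R+K)(x,t)\,dt\Big)^{1/2}+2\sqrt{2n}\bigg].
\]
Since $r$ is large and $K\le1$, it follows that $\int_0^\tau R(x,t)\,dt\ge1$. Thus $J_\tau(x)\le e^{-1}<1/2$. We conclude that $(1-J_S)_+\le2(1-J_\tau)_+$ at every point of $B'$, whether or not $\tau<S$. Now \eqref{eq:goal} follows from \eqref{eq:stopped}.
\end{proof}

\section{Consequences and examples}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:holonomy}]
The holonomy group of the universal cover is the restricted holonomy group of $g_0$. For a Ricci-flat K\"ahler metric it is contained in $SU(n/2)$. Each of the groups $SU(m)$, $Sp(m)$, $G_2$ and $\mathrm{Spin}(7)$ is simply connected and fixes a nonzero spinor \cite{Hit,Wang}. The same then holds for their products. So the universal cover is spin and has a nonzero parallel spinor, and Theorem~\ref{thm:main} applies.
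\end{proof}

The first example gives metrics covered by Corollary~\ref{cor:holonomy} which do not have bounded geometry.

\begin{example}
Let $p_j\in\mathbb R^3\setminus\{0\}$ be distinct points with $\sum_j|p_j|^{-1}<\infty$. The Gibbons-Hawking ansatz with potential $\frac12\sum_j|x-p_j|^{-1}$ gives a complete simply connected hyperk\"ahler four-manifold \cite{AKL}. A segment joining two of the points and avoiding the others lifts to a minimal sphere, whose area is proportional to the length of the segment.

Choose the points so that $|p_{2j}-p_{2j+1}|\to0$. By the Gauss equation and the Gauss-Bonnet theorem, the sectional curvature is then unbounded. It can be made to grow as fast as we like along a sequence of points. Nevertheless, the stationary flow is the only instantaneously complete Ricci flow from this metric.

The Tian-Yau metrics \cite{TY} on the complement of a smooth anticanonical curve in a del Pezzo surface give examples of a different kind. Their curvature is bounded, but their injectivity radius tends to zero at infinity.
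\end{example}

The second example shows that a spin structure on $B$ alone is not enough in Theorem~\ref{thm:local}.

\begin{example}\label{ex:cigar}
For small $\lambda>0$, consider the cigar soliton
\[
 g(t)=\frac{\lambda^2|dz|^2}{e^{4t/\lambda^2}+|z|^2}\qquad\text{on }\mathbb C .
\]
Let $B$ be a unit ball at time zero whose center has distance $2$ from the origin. It is an annulus which is very close to a thin flat cylinder, and $R>0$ on it. The rotationally invariant orthonormal frame defines a spin structure on $B$. A unit spinor which is constant in this frame satisfies $\sup_B|D\psi_0|\to0$ as $\lambda\to0$.

On the other hand, $|z|\le e^{3/\lambda}$ on $B$. So at time $t=2\lambda$,
\[
 \frac{dV_t}{dV_0}=\frac{1+|z|^2}{e^{8/\lambda}+|z|^2}\le2e^{-2/\lambda}\qquad\text{on }B,
\]
and \eqref{eq:local} fails for small $\lambda$. The reason is that this spin structure does not extend over the tip of the cigar. By contrast, Theorem~\ref{thm:local} shows that if a thin flat cylinder, or its product with a Euclidean ball, carries a parallel spinor for a spin structure of the ambient manifold, then it keeps most of its volume for a time independent of its thickness.
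\end{example}

\end{document}
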